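\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Ricci-flat ALG four-manifolds with generic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-flat hyperk\"ahler gravitational instanton of type ALG has one of seven cone angles at infinity and has Euler number at most ten. The ALG counterpart of the question of Bando, Kasue and Nakajima asks whether every simply connected Ricci-flat ALG four-manifold is hyperk\"ahler. We prove that the answer is negative. We construct infinitely many complete simply connected Ricci-flat four-manifolds with holonomy $SO(4)$, each asymptotic to the product of a flat two-dimensional cone and a flat torus. Their Euler numbers tend to infinity and their cone angles tend to zero.
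\end{abstract}

\maketitle

\section{Introduction}

Complete Ricci-flat four-manifolds with decaying curvature, or gravitational instantons, are the local models for degenerations of Einstein metrics. Their ends have been analyzed in \cite{BKN, PT, CC, CL, SZ}. When the curvature decays faster than quadratically, the standard types of ends are ALE, ALF (including AF), ALG and ALH, with volume growth of order $4$, $3$, $2$ and $1$. This paper concerns the third type. A complete four-manifold $(M,g)$ is called ALG if, outside a compact set, it is diffeomorphic to a flat $T^2$-bundle over the end of a flat two-dimensional cone, and the flat metric $g_\infty$ satisfies
\begin{equation}\label{alg}
|\nabla^k(g-g_\infty)|=O(r^{-a-k}),\qquad k\geq 0,
\end{equation}
for some $a>0$. Here $r$ is the radial function of the cone. For each type of end, a basic problem is whether a simply connected Ricci-flat manifold must be hyperk\"ahler.

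When the end is ALE, the hyperk\"ahler examples are those of Kronheimer \cite{Kr}, and the problem is the question of Bando, Kasue and Nakajima \cite{BKN}. When the end is ALF or AF, the answer is negative, as the Kerr, Taub-bolt and Chen-Teo \cite{CT} metrics show. These metrics are Hermitian. Li and Sun \cite{LS1} have constructed AF examples which are not.

When the end is ALG, hyperk\"ahler examples were constructed in \cite{CK, BM, He}. Chen and Chen \cite{CC} proved that a non-flat hyperk\"ahler ALG manifold is the complement of a singular fibre in a rational elliptic surface. Its Euler number is therefore at most $10$, and its cone angle is $2\pi$ times one of $\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56$. By the classification of Li \cite{Li}, Hermitian non-K\"ahler instantons are never ALG. The periodic solutions of \cite{My, KN, KWY} have quotients with generic holonomy and quadratic volume growth, but these are asymptotic to non-flat Kasner metrics, whose curvature decays exactly quadratically. To our knowledge, every Ricci-flat ALG manifold found so far is locally hyperk\"ahler. Our main theorem shows that this is not a general phenomenon.

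\begin{theorem}\label{main}
For every sufficiently large integer $n$, there is a complete simply connected Ricci-flat four-manifold $(M_n,g_n)$ with the following properties.
\begin{enumerate}
\item The holonomy group of $g_n$ is $SO(4)$, and the Euler number of $M_n$ is $4n^2+2$.
\item $g_n$ satisfies \eqref{alg} with $a=1$ and
$$g_\infty=dr^2+r^2d\vartheta^2+g_{T^2},\qquad \vartheta\in\R/\alpha_n\Z,$$
where $g_{T^2}$ is a flat metric on the two-torus.
\item $C^{-1}n^{-4}\leq\alpha_n\leq Cn^{-4}$ for a constant $C$ independent of $n$.
\end{enumerate}
\end{theorem}

In particular, neither finiteness statement of the hyperk\"ahler theory follows from the Einstein equation alone.

\begin{corollary}\label{cor}
Complete simply connected Ricci-flat four-manifolds with quadratic volume growth and $|\mathrm{Rm}|=O(r^{-3})$ realize infinitely many homotopy types and infinitely many tangent cones at infinity.
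\end{corollary}

The construction starts from a quotient of a periodic metric of Khuri, Weinstein and Yamada \cite{KWY}. Its end is Kasner with exponents $(\frac23,\frac23,-\frac13)$, so one circle shrinks at infinity. Far out on this end we insert a chessboard of Taub-NUT spaces of alternating orientations, fibred by the short circle. For the correct density of the chessboard, the exponents beyond it are $(0,0,1)$, and this Kasner metric is flat.

The change of exponents is the one given by the rule of Belinskii, Khalatnikov and Lifshitz \cite{BKL}. Doubly periodic arrays of Taub-NUT spaces of one orientation are the necks of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}. A chessboard of oppositely oriented Eguchi-Hanson spaces was studied by Brendle and Kapouleas \cite{BK}, who found it obstructed. The closest recent work is that of Li and Sun \cite{LS2}, who construct Einstein metrics on $S^4$ which collapse to an interval and bubble off a Kerr metric.

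Our method does not settle the ALE case. It also leaves the following open.

\begin{question}
Is every simply connected Ricci-flat ALH four-manifold hyperk\"ahler?
\end{question}

The paper is organized as follows. In \S 2, we describe the local models and their infinitesimal deformations. In \S 3, we build the approximate solution. The uniform linear estimate is proved in \S 4. In \S 5, we solve the Einstein equation up to a gauge term and one obstruction. Both are shown to vanish in \S 6, where the proof of Theorem \ref{main} is completed.

\section{Local models}

For a one-form $\xi$, let $D\xi$ be the symmetric part of $\nabla\xi$. For a symmetric two-tensor $h$, let $Bh=-\dv h+\frac12d\tr h$. We write $\ric'$ for the linearized Ricci operator, $L$ for the Lichnerowicz Laplacian, and $\Delta=\tr\nabla^2$ on functions. Recall from \cite{Be} that
\begin{equation}\label{basic}
\ric'(h)+DBh=\tfrac12Lh,\qquad 2BD\xi=\nabla^*\nabla\xi-\ric(\xi),\qquad B\ric=0.
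\end{equation}
On a Ricci-flat manifold, $BL=\nabla^*\nabla B$ and $\ric'(D\xi)=0$. Throughout the paper,
$$\gamma=\tfrac9{10}.$$

\subsection{Kasner metrics}
If $\sum p_j=\sum p_j^2=1$, the metric $g=dr^2+\sum_{j=1}^3r^{2p_j}dx_j^2$ is Ricci-flat. We write $x=(x_1,x_2)$ and $t=x_3$, and we only use
$$p^-=(\tfrac23,\tfrac23,-\tfrac13),\qquad p^+=(0,0,1).$$
A tensor which is diagonal in the natural orthonormal frame is identified with the vector $(h_0,h_1,h_2,h_3)$ of its entries, where $h_0$ is the radial entry. Put
$$\E=\{h_1=h_2\}\subset\R^4,\qquad e=(1,-p),\qquad k=(1,p)=D(r\,dr).$$
Then $g$ and $k$ form a basis of the orthogonal complement of $e$ in $\E$.

\begin{lemma}\label{kasner}
The solutions $h(r)\in\E$ of $Lh=0$ are
$$h=u+u'\log r+(br^2+b'r^{-2})e,\qquad u,u'\in\operatorname{span}(g,k),\quad b,b'\in\R.$$
Moreover $Bg=Bk=0$, $B(r^2e)=-4r\,dr$ and $D(r^{-1}dr)=-r^{-2}e$.
\end{lemma}

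\begin{proof}
The level sets of $r$ have principal curvatures $p_j/r$. The curvature operator is diagonal, with $K_{0j}=p_j(1-p_j)r^{-2}$ and $K_{ij}=-p_ip_jr^{-2}$ for $i,j\geq1$. For diagonal $h(r)$, we have $(Lh)_i=(\nabla^*\nabla h)_i-2\sum_{j\neq i}K_{ij}h_j$, where
$$(\nabla^*\nabla h)_0=-\Delta h_0+\frac2{r^2}\sum_jp_j^2(h_0-h_j),\qquad
(\nabla^*\nabla h)_j=-\Delta h_j+\frac{2p_j^2}{r^2}(h_j-h_0).$$
This gives the first of the formulas
$$Lh=-h''-\frac{h'}r+\frac{2\langle h,e\rangle}{r^2}e,\qquad
Bh=\Big(\frac{(h_1+h_2+h_3-h_0)'}2-\frac{\langle h,e\rangle}r\Big)dr,$$
and the second is immediate from the definition of $B$. Since $|e|^2=2$, the lemma follows.
\end{proof}

\subsection{The Taub-NUT metric}
Let $y=(x_1,x_2,z)\in\R^3$ and $V=1+|y|^{-1}$. Let $\theta$ be a connection form with period $4\pi$ on a circle bundle over $\R^3\setminus\{0\}$, with $d\theta=\pm*dV$. The metric $Vdy^2+V^{-1}\theta^2$ extends to a complete hyperk\"ahler metric on $\R^4$, on which $x_1,x_2,z$ are smooth harmonic functions. Its space of $L^2$ harmonic two-forms is one-dimensional \cite{Hi}.

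\begin{lemma}\label{tn}
Suppose that $Lh=0$ on the Taub-NUT space and $h=O(|y|^{-\gamma})$. If $h$ is invariant under an isometry covering the rotation by $\pi/2$ about the $z$-axis, then $h$ is a multiple of $\nabla^2z$.
\end{lemma}

\begin{proof}
Interior estimates on local covers give $\nabla^jh=O(|y|^{-\gamma-j})$. The trace of $h$ is harmonic, so it vanishes. Trace-free tensors are sections of $\Lambda^+\otimes\Lambda^-$. One factor has a parallel frame, and $L$ acts on the three resulting components $\alpha$ of $h$ as the Hodge Laplacian on two-forms. The one-form $d^*\alpha$ is harmonic and decays, so it is zero by the maximum principle. Hence $\alpha$ is closed and coclosed.

The fibre averages of the components of $\alpha$ in the frame $(dy,\theta)$ have Euclidean Laplacian $O(|y|^{-3-\gamma})$. Thus the fibre average of $\alpha$ equals $|y|^{-1}\alpha_0+O(|y|^{-1-\gamma})$, with derivatives, where $\alpha_0$ has constant components. The average is closed, which forces $\alpha_0=0$. It differs from $\alpha$ by $O(|y|^{-1-\gamma})$, because the fibres have bounded length. So $\alpha\in L^2$.

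It follows that the decaying solutions form a space of dimension at most three. It is spanned by $\nabla^2x_1,\nabla^2x_2,\nabla^2z$, which are $O(|y|^{-2})$. The invariance selects the last one.
\end{proof}

\subsection{The cap}
The next metric is a quotient of one of the periodic metrics of \cite{KWY}. We recall its construction because we need its explicit form. For $R>0$ and $\zeta,\phi_1,\phi_2\in\R/2\pi\Z$, the metric
\begin{equation}\label{weyl}
g_N=R\big(e^{2v}d\phi_1^2+e^{-2v}d\phi_2^2\big)+e^{2\psi}R^{-1/2}(dR^2+d\zeta^2)
\end{equation}
is Ricci-flat if and only if Weyl's equations hold:
\begin{equation}\label{weyleq}
v_{RR}+R^{-1}v_R+v_{\zeta\zeta}=0,\qquad d\psi=R(v_R^2-v_\zeta^2)\,dR+2Rv_Rv_\zeta\,d\zeta.
\end{equation}
The first equation says that $v$ is an axisymmetric harmonic function on $\R^3$ minus the axis. With $K_0$ the modified Bessel function, take
$$v=-\frac2\pi\sum_{j\geq1\text{ odd}}\frac1jK_0(jR)\sin j\zeta .$$
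Then $\psi$ is even and $\pi$-periodic in $\zeta$. The Laplacian of $v$ on $\R^3$ is the measure on the axis with density $\pi\operatorname{sgn}(\sin\zeta)$.

On $|\zeta|<\pi$, put $R=\rho_1\rho_2$, $\zeta=\frac12(\rho_2^2-\rho_1^2)$ and $\varrho=\frac12(\rho_1^2+\rho_2^2)$. The flat metric on $\mathbb C^2$ has the form \eqref{weyl} with $v_0=\frac12\log(\rho_1/\rho_2)$ and some $\psi_0$. The difference $f=v-v_0$ is harmonic across the axis, so it is a smooth function of $(R^2,\zeta)$. It is odd in $\zeta$. By \eqref{weyleq},
$$d(\psi-\psi_0)=f_\zeta\,d\varrho+\frac{f_R}R(\zeta\,d\varrho-\varrho\,d\zeta)+R(f_R^2-f_\zeta^2)\,dR+2Rf_Rf_\zeta\,d\zeta .$$
So $\psi-\psi_0$ is smooth in $(\rho_1^2,\rho_2^2)$. We normalize it to vanish at the origin. It then equals $f$ on $\{\rho_1=0\}$ and $-f$ on $\{\rho_2=0\}$. Therefore
$$g_N=e^{2(\psi-\psi_0)}(d\rho_1^2+d\rho_2^2)+e^{2f}\rho_1^2d\phi_1^2+e^{-2f}\rho_2^2d\phi_2^2$$
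is smooth in the coordinates $\rho_je^{i\phi_j}$. The same holds after the shift $\zeta\mapsto\zeta+\pi$.

We obtain a complete Ricci-flat manifold $(N,g_N)$. The torus action has two fixed points, so $N$ has Euler number $2$. Both $\phi_j$-circles are contractible, and the $\zeta$-circle generates $\pi_1(N)$. The formula for $v_0$ also shows that
\begin{equation}\label{vbound}
R|v_R|+|\sin\zeta|\,|v_\zeta|\leq C .
\end{equation}
As $R\to\infty$, both $v$ and $d\psi$ decay exponentially. Let $r$, $x$ and $t$ be suitable constant multiples of $R^{3/4}$, $(\phi_1,\phi_2)$ and $\zeta-\pi/2$. Then, with all derivatives,
\begin{equation}\label{capend}
g_N=g_-+O\big(\exp(-cr^{4/3})\big),\qquad g_-=dr^2+r^{4/3}dx^2+r^{-2/3}dt^2 .
\end{equation}
Let $\eta_0$ and $\beta_0$ be the periods of $x_j$ and $t$. The metric $s^2g_N$ is also asymptotic to $g_-$, with periods $s^{1/3}\eta_0$ and $s^{4/3}\beta_0$.

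A tensor on $N$ is called \emph{invariant} if it is preserved by the torus action and by the isometries
$$\phi_1\mapsto-\phi_1,\qquad \zeta\mapsto\pi-\zeta,\qquad(\phi_1,\phi_2,\zeta)\mapsto(\phi_2,\phi_1,-\zeta).$$

\begin{lemma}\label{cap}
The invariant solutions of $Lh=0$ on $N$ with $h=O(r^{1/10})$ form a space of dimension at most two.
\end{lemma}

\begin{proof}
We have $\nabla h=O(r^{-9/10})$ and $\nabla^*\nabla Bh=0$. Hence $Bh=0$ and $\ric'(h)=0$. The function $\tr h$ is harmonic on $N$. It defines a harmonic function of sublinear growth on $\R^3$, so it is constant.

\smallskip
\noindent{\it Step 1.} Let $\ell_j=|\partial_{\phi_j}|$. By invariance,
$$h=2u_1\ell_1^2d\phi_1^2+2u_2\ell_2^2d\phi_2^2+h_*,$$
where the $u_j$ are smooth functions on $N$ and $h_*$ is a tensor on the orbit space $\{R>0\}$. For any metric of this block form, put $R=\ell_1\ell_2$ and $v=\frac12\log(\ell_1/\ell_2)$. The trace of the Ricci tensor along the orbits vanishes if and only if $*dR$ is closed, where $*$ is the Hodge star of the orbit space. For $g_N$ we have $*dR=d\zeta$.

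The variations of $R$ and $v$ in the direction $h$ are $\dot R=R(u_1+u_2)$ and $\dot v=\frac12(u_1-u_2)$. The variation of $*dR$ is a closed one-form. It suffices to show that $h=0$ whenever $\tr h$ and the period of this form both vanish.

In that case the form is $d\dot\zeta$ for a periodic function $\dot\zeta$, which we may take odd in $\zeta$. We have
$$|d\dot\zeta|\leq C(1+r)^{1/10}|dR|.$$
Since $(R,\zeta)$ are conformal coordinates, it follows that
\begin{equation}\label{zbound}
|\dot R|\leq C(1+r)^{1/10}R,\qquad|\dot\zeta|\leq C(1+r)^{1/10}|\sin\zeta| .
\end{equation}

\smallskip
\noindent{\it Step 2.} Let $Z=\dot R\,\partial_R+\dot\zeta\,\partial_\zeta$ and $h'=h-\mathcal L_Zg_N$ on $\{R>0\}$. The deformation $h'$ fixes $R$ and $*dR$, hence also the conformal structure of the orbit space. It is thus a variation $(v',\psi')$ of the functions in \eqref{weyl}, and it satisfies the linearization of \eqref{weyleq}. By \eqref{vbound} and \eqref{zbound}, the harmonic function $v'=\dot v-Zv$ is bounded near the axis and has sublinear growth. So it is constant. It is odd in $\zeta$, so $v'=0$. Consequently $\psi'$ is constant.

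Consider $|d\ell_1|^2$ near an interior point of the segment $\{R=0,\ 0<\zeta<\pi\}$. It is a smooth function equal to $1+O(R^2)$. Its variation in the direction $h$ tends to zero as $R\to0$, because $h$ is smooth and rotation invariant. Its variation in the direction $\mathcal L_Zg_N$ is $Z|d\ell_1|^2$, which also tends to zero. Its variation in the direction $h'$ is $-2\psi'|d\ell_1|^2$. Hence $\psi'=0$ and $h=\mathcal L_Zg_N$.

\smallskip
\noindent{\it Step 3.} By \eqref{zbound}, $Z$ is locally bounded on $N$. It satisfies $\nabla^*\nabla Z=Bh=0$ outside a finite union of surfaces, so it extends smoothly. Also $2\dv Z=\tr h=0$. The flux of $Z$ through each level set of $r$ is therefore zero, and the radial component of $Z$ vanishes somewhere on each $\zeta$-circle. These circles have length $O(r^{-1/3})$, and the radial component has gradient $O(r^{1/10})$. Together with \eqref{zbound}, this gives $|Z|=O(r^{1/10-1/3})$. The maximum principle implies $Z=0$.
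\end{proof}

\section{The approximate solution}

Let $n$ be large, let $\nu\in[\frac12,\frac56]$, and put $\lambda=\nu-\frac13$. Unless stated otherwise, constants are independent of $n$ and $\nu$. Define $\delta,s,\ve>0$ by
$$s^{1/3}\eta_0=2n\delta,\qquad s^{4/3}\beta_0=2\nu\delta^2=4\pi\ve .$$
Then
\begin{equation}\label{scales}
\delta\asymp n^{-2},\qquad s\asymp\delta^{3/2},\qquad\ve\asymp\delta^2 .
\end{equation}
On the end of $(N,s^2g_N)$, the coordinates $x_j$ have period $2n\delta$ and $t$ has period $4\pi\ve$. We will join $g_-$ on $\{r<1\}$ to the flat metric
$$g_+=dr^2+dx^2+(1+\lambda(r-1))^2dt^2\qquad\text{on }\{r>1\}.$$
This is the Kasner metric with exponents $p^+$ in the variable $\tilde r=r-1+\lambda^{-1}$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{The chessboard}
Let $Y=(\R^2/2n\delta\Z^2)\times\R$, with coordinates $y=(x,z)$. Let $\Sigma$ consist of the $4n^2$ points $q=(i\delta,j\delta,0)$, and give $q$ the sign $(-1)^{i+j}$. Write $d=\operatorname{dist}(y,\Sigma)$.

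Let $U$ be the harmonic function on $Y\setminus\Sigma$ with a pole $\ve/|y-q|$ at each $q$ and with $U+\nu|z|\to0$ as $|z|\to\infty$. It exists because $4\pi\ve/\delta^2=2\nu$. Let $U'$ be the decaying harmonic function with poles $(-1)^{i+j}\ve/|y-q|$. Each of $U,U'$ is $\nu\delta$ times a fixed function of $y/\delta$. By Fourier expansion in $x$,
\begin{equation}\label{green}
|\partial^j(U+\nu|z|)|+|\partial^jU'|\leq C_j\delta^{1-j}\exp(-c|z|/\delta)\qquad\text{for }|z|\geq\delta .
\end{equation}

The form $*dU'$ has flux $\mp4\pi\ve$ around each point of $\Sigma$ and flux zero through horizontal tori. It is thus the curvature of a connection form $\theta$, of period $4\pi\ve$, on a circle bundle over $Y\setminus\Sigma$. We choose $\theta$ with trivial holonomy in the limit $z\to-\infty$. The holonomy is then trivial in the limit $z\to+\infty$ as well. Indeed, the flux through $\{x_2=\delta/2\}$ vanishes because $U'$ is odd under $x_1\mapsto\delta-x_1$, and similarly in the other direction.

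On each side of $\Sigma$ we can therefore write $\theta=dt+a$, where $a$ has no $dz$ component and obeys the bounds \eqref{green}. We multiply $a$ and $U+\nu|z|$ by $1-\chi(16|z|)$, keeping the names $\theta$ and $U$. This change is exponentially small in $1/\delta$.

Adding one point over each $q\in\Sigma$ gives a smooth four-manifold. We call its part $\{|z|\leq\frac14\}$ the \emph{slab}. Setting
$$r=1+z-\tfrac14\nu z|z| ,$$
we glue the slab to $N$ on one side and to the flat end on the other. This defines $M=M_n$. The maps
$$\tau_1(x,t)=(-x_2,x_1,t+2\pi\ve),\quad\tau_2(x,t)=(\delta-x_1,x_2,t),\quad\tau_3(x,t)=(x_1,-x_2,-t)$$
are isometries of $N$. The first two preserve $*dU'$ and the third reverses it. They therefore extend to $M$, with $\tau_1^*\theta=\tau_2^*\theta=\theta$ and $\tau_3^*\theta=-\theta$. On the flat end they are given by the same formulas, up to translations in $t$. The finite group they generate is transitive on $\Sigma$ and contains lifts of the translations by $2\delta\Z^2$. \emph{All tensors on $M$ will be invariant under this group.}

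\subsection{The metric}
Let $V_0=1-\nu|z|$ and $A=\frac23dx^2+(\nu-\frac23)\theta^2$. Write $\theta$ in place of $dt$ in $g_\pm$. Taylor expansion gives, for $\pm z\geq0$,
$$g_\pm=V_0\,dy^2+V_0^{-1}\theta^2+zA+(\nu-\tfrac23)|z|\,dx^2+S .$$
Here $S$ is diagonal, and its entries are $z^2$ times smooth functions of $z$ on each side. With $V=1+U$, define on the slab
\begin{equation}\label{gbar}
\bar g=V\,dy^2+V^{-1}\theta^2+\chi(d/\ve)\,zA+\chi(|z|/\delta)\big((\nu-\tfrac23)|z|\,dx^2+S\big).
\end{equation}
This metric is smooth over $\Sigma$, because $V$ and $\theta$ differ there from Taub-NUT data by a smooth function and a smooth one-form on $Y$. Put $\bar g=s^2g_N$ for $r\leq\frac18$, and interpolate to $g_-$ on $\frac18\leq r\leq\frac14$. Put $\bar g=g_\pm$ on the rest of $M$.

Choose positive invariant functions $\rho$ and $w$, uniformly comparable to the following.
$$
\begin{array}{c|c|c}
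\text{region}&\rho&w\\ \hline
\text{inside the slab}&\ve+d&(\rho+\ve/\rho)^\gamma\\
\text{outside the slab, }r<1&s+r&\rho^{1/10}\\
\text{outside the slab, }r>1&r&\rho^{-1}
\end{array}
$$
We have $\rho^{2+j}|\nabla^j\mathrm{Rm}(\bar g)|\leq C_j$ and $w\leq C$. On the slab, $w\geq c\delta^\gamma$.

At each point we measure tensors by scale invariant H\"older norms, after pulling them back to the ball of radius $c\rho$ in the tangent space. Dividing by a weight and taking the supremum over $M$ gives a weighted norm. We use three spaces:
\begin{itemize}
\item $\cX$, the symmetric two-tensors in $C^{2,1/2}$ with weight $w$;
\item $\cZ$, the one-forms in $C^{1,1/2}$ with weight $w\rho^{-1}$;
\item $\cY$, the symmetric two-tensors in $C^{0,1/2}$ with weight $w\rho^{-2}$.
\end{itemize}
Finally, let $\varphi(z)=\chi(|z|/\delta)|z|$ and
$$\Xi=-\tfrac12\delta^{\gamma-1}\varphi''\,(dx^2+2dz^2),\qquad\Upsilon=\ve^{-1}\big(1-\chi(d/\ve)\big)\nabla^2_{\bar g}z .$$
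Both are uniformly bounded in $\cY$.

\begin{lemma}\label{error}
We have $\ric(\bar g)=(\nu-\frac23)\delta^{1-\gamma}\,\Xi+E$, with $\|E\|_\cY\leq C\delta^{11/10}$.
\end{lemma}

\begin{proof}
Outside the slab, $E$ is supported in $\{\frac18\leq r\leq\frac14\}$ and is exponentially small by \eqref{capend}. On the slab it suffices to prove $E=O(\delta^2\rho^{-2})$. All estimates below hold with scale invariant derivatives.

Let $g_0=dy^2+dt^2$. Three kinds of tensors solve the linearized Einstein equation at $g_0$: those with affine coefficients, the tensors $u\,(dy^2-dt^2)$ with $u(y)$ harmonic, and the tensors $a\,dt$ with $a$ a one-form on $Y$ and $d*da=0$. Call a sum of such tensors \emph{admissible}. We also have
\begin{equation}\label{flatric}
\ric'_{g_0}\big(f_0dz^2+f_1dx^2+f_3dt^2\big)=-\tfrac12f_1''(dx^2+2dz^2)-\tfrac12f_3''(dt^2+dz^2)
\end{equation}
for functions $f_j(z)$.

Suppose first that $d\leq\delta/4$. Then $U=\ve/d+U_0+O(d)$ with a constant $U_0=O(\delta)$. Let $g_q$ be the exact Taub-NUT metric with potential $1+U_0+\ve/d$. In a suitable gauge, its connection differs from $\theta$ by a smooth one-form of size $O(d)$. So $\bar g-g_q=O(\rho)$, which gives $E=O(\ve^{-1})$ for $d\leq2\ve$. For $d\geq2\ve$, in local trivializations, $g_q=g_0+O(\ve/\rho)$, and $\bar g-g_q$ is an admissible tensor of size $O(\rho)$ plus $O(\ve)$. Hence $E=O((\ve+\rho^2)\rho^{-2})=O(\delta^2\rho^{-2})$.

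Suppose next that $d\geq\delta/4$ and $|z|\leq2\delta$. Then $\bar g-g_0-(\nu-\frac23)\varphi\,dx^2$ is an admissible tensor of size $O(\delta)$ plus $O(\delta^2)$. By \eqref{flatric}, $E=O(1)$.

Finally, let $|z|\geq2\delta$. By \eqref{green}, $\bar g$ differs from the Ricci-flat metric $g_\pm$ by an admissible tensor of size $O(\delta\exp(-c|z|/\delta))$ plus $O(|z|\delta\exp(-c|z|/\delta))$. Since $g_\pm=g_0+O(|z|)$, we obtain $E=O(\exp(-c'|z|/\delta))$.
\end{proof}

\section{Linear estimates}

Choose cutoff functions $\chi_\pm$ of $r$. We take $\chi_-=1$ for $r\leq\frac13$ and $\chi_-=0$ for $r\geq\frac12$, and we take $\chi_+=0$ for $r\leq2$ and $\chi_+=1$ for $r\geq3$. Let $\widehat\cX=\cX\oplus\chi_+\E$, where $\E$ refers to the orthonormal frame of $g_+$. With respect to $\bar g$, define
$$\cT(h,\xi)=\ric'(h)+D\xi,\qquad(h,\xi)\in\widehat\cX\times\cZ .$$
The tensors $e$ and $k$ below are those of $g_-$ on $\{r<1\}$ and those of $g_+$ on $\{r>1\}$. We introduce six pairs:
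\begin{align*}
P_1&=\big(\chi_-\bar g,\ B(\chi_-\bar g)\big),&
P_2&=\big(\chi_-k-D(\chi_-r\,dr),\ B(\chi_-k)\big),\\
P_3&=\big(\chi_+\bar g,\ B(\chi_+\bar g)\big),&
P_4&=\big(\chi_+k,\ B(\chi_+k)\big),\\
P_5&=\delta^{\gamma-1}\chi(z/\delta)\big(\tfrac12\partial_\lambda g_+,\ 0\big),&
P_6&=\delta^{\gamma-1}\chi(-z/\delta)\,(h_6,\xi_6),
\end{align*}
where
$$h_6=\chi(r/s)\,r^2e+D\big((1-\chi_-)r^{-1}dr\big),\qquad\xi_6=-4\chi(r/s)\,r\,dr .$$
The pair $P_2$ is computed with $g_-$, and it is supported in $\{\frac13\leq r\leq\frac12\}$. The functions $\chi(\pm z/\delta)$ are extended as constants beyond the slab. Near $r=1$ we have $h_6=(r^2-r^{-2})e$. Thus $h_6$ and $\partial_\lambda g_+$ both vanish at $r=1$. By \eqref{scales},
\begin{equation}\label{loss}
\|P_i\|_{\widehat\cX\times\cZ}\leq C\big(s^{-1/10}+\delta^{\gamma-1}\big)\leq C\delta^{-1/5}.
\end{equation}
Put $\Theta_i=\cT P_i$. By \eqref{basic}, the tensors $\Theta_1,\dots,\Theta_4$ are $\frac12L(\chi_\mp g_\mp)$ and $\frac12L(\chi_\mp k)$, computed in the Kasner metrics. They are supported where $d\chi_\mp\neq0$.

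\begin{lemma}\label{kinks}
Up to terms tending to zero in $\cY$ as $n\to\infty$, each of $\Xi,\Theta_5,\Theta_6$ has the form $\delta^{\gamma-2}\Psi(z/\delta)$. Here $\Psi$ is a fixed smooth function, supported in $\{1\leq|z|\leq2\}$, with values in $\E=\operatorname{span}(dz^2,dx^2,dt^2)$. The three integrals $\int\Psi\,dz$ form a basis of $\E$.
\end{lemma}

\begin{proof}
For $\Xi$ this is the definition, and the integral is $-(dx^2+2dz^2)$.

In the exact metrics $g_\pm$, the operator $\cT$ annihilates $(\partial_\lambda g_+,0)$. By Lemma \ref{kasner}, it also annihilates $(h_6,\xi_6)$ for $r\geq2s$. By \eqref{capend}, the part of $\Theta_6$ in $\{r\leq\frac14\}$ has norm $O(\delta^{\gamma-1}s^{19/10})$. On the slab, replacing $\bar g$ by $g_\pm$ changes $\Theta_5$ and $\Theta_6$ by $O(\delta)$ in $\cY$, by \eqref{green}. The remaining terms are supported in $\{\delta\leq|z|\leq2\delta\}$. Up to another error $O(\delta)$, we may compute them with $g_0$ and the leading Taylor terms at $z=0$.

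Since $\frac12\partial_\lambda g_+=z\,dt^2+O(z^2)$, formula \eqref{flatric} gives the integral $-\frac12(dt^2+dz^2)$ for $\Theta_5$. For $\Theta_6$, the term $\ric'$ contributes a combination of the two integrals already found, again by \eqref{flatric}. The term $D$ contributes $-4\int(\chi(-z))'\,dz=4$ times $dz^2$. These three tensors are independent.
\end{proof}

By Lemma \ref{cap}, there are two compactly supported invariant tensors on $N$ such that no nonzero solution in that lemma is $L^2$-orthogonal to both. Let $\cX_0\subset\cX$ be defined by the following six linear conditions.
\begin{enumerate}
\item On $N$, $h$ is orthogonal to these two tensors.
\item The $\E$-component of $h$ in the frame $(dy,\theta)$ has average zero on $\{z=\delta\}$.
\item $\int_M\langle h,\Upsilon\rangle=0$.
\end{enumerate}

\begin{proposition}\label{linear}
For large $n$, the map
$$\cX_0\times\R^6\times\R\times\R\to\cY,\qquad(h,a,b,\mu)\mapsto\tfrac12Lh+\sum_{i=1}^6a_i\Theta_i+b\,\Xi+\mu\Upsilon$$
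is an isomorphism. Its inverse is bounded uniformly in $n$ and $\nu$.
\end{proposition}

\begin{proof}
\noindent{\it Step 1.} We first prove the uniform estimate. The Schauder estimates give
$$\|h\|_\cX\leq C\big(\|Lh\|_\cY+\sup|h|/w\big).$$
If the estimate fails, there is thus a sequence with $n\to\infty$ along which the images tend to zero, $\|h\|_\cX\leq C$, and
$$\sup|h|/w+|a|+|b|+|\mu|=1 .$$
We may assume that $\nu,a,b,\mu$ converge, and we use the same letters for their limits.

Take any sequence of base points. Rescale lengths by the value of $\rho$ there, and divide $h$ by the value of $w$. After passing to a subsequence, we obtain a limit $h_\infty$, with $C^2$ convergence on local covers. It is constant in each direction in which the period of $h$ is $o(\rho)$. If this holds for $x$ and $t$, then invariance under the $\tau_j$ forces $h_\infty$ to take values in $\E$. We list all the possible limits, up to constant rescaling, and show that $h_\infty=0$ in each.

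\smallskip
(a) \emph{Slab, $\rho\asymp\ve$.} The limit is the Taub-NUT space, with $\frac12Lh_\infty+\mu\Upsilon_\infty=0$ and $h_\infty=O(|y|^{-\gamma})$. Here $\Upsilon_\infty=(1-\chi(|y|))\nabla^2z$. Pair the equation with $\nabla^2z$. The boundary terms tend to zero, so $\mu=0$. Lemma \ref{tn} and condition (3) give $h_\infty=0$.

(b) \emph{Slab, $\ve\ll\rho\ll\delta$.} The components of $h_\infty$ are harmonic on $\R^3\setminus\{0\}$ and bounded by $C|y|^{-\gamma}$. They vanish because $0<\gamma<1$.

(c) \emph{Slab, $\rho\asymp\delta$.} The limit lives on $(\R^2/2\Z^2)\times\R$ minus four points, and it is bounded by $C(d+d^{-1})^\gamma$. The singularities are removable. By Lemma \ref{kinks}, $\frac12\Delta h_\infty$ is the combination of the three functions $\Psi$ with coefficients $b,a_5,a_6$. The horizontal average of $h_\infty$ is affine on $z>2$ and on $z<-2$. It grows sublinearly, so both slopes vanish. Integration in $z$ gives $b=a_5=a_6=0$. Now $h_\infty$ is harmonic of sublinear growth, hence constant. It lies in $\E$ by invariance, and it vanishes by condition (2).

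(d) \emph{Slab, $\delta\ll\rho\ll1$.} The limit is an affine function of $z$ on a half-line, bounded by $C|z|^\gamma$. So it is zero.

(e) \emph{$r<1$ and $\rho\asymp1$.} The tensor $h_\infty+\chi_-(a_1g_-+a_2k)$ lies in the kernel of $L$ for $g_-$ on $0<r<1$. It is bounded, and it tends to zero as $r\to1$. By Lemma \ref{kasner}, it vanishes. Since $h_\infty\to0$ as $r\to0$, we get $a_1=a_2=0$ and $h_\infty=0$.

(f) \emph{$r>1$ and $\rho\asymp1$.} The same argument for $g_+$, using $h_\infty\to0$ as $r\to\infty$, gives $a_3=a_4=0$ and $h_\infty=0$.

(g) \emph{$s\ll r\ll1$, or $r\gg1$.} The limit solves $Lh_\infty=0$ for a Kasner metric on $0<r<\infty$. It is bounded by $Cr^{1/10}$ or by $Cr^{-1}$, respectively. It vanishes by Lemma \ref{kasner}.

(h) \emph{$r=O(s)$.} The limit is an invariant solution on $N$, because the translations by $2\delta\Z^2$ become dense in the torus. It is $O(r^{1/10})$, so it vanishes by condition (1).

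\smallskip
Cases (a), (c), (e) and (f) show that $a,b,\mu$ tend to zero. We can then choose base points with $|h|/w\geq\frac12$. The corresponding limit is nonzero, which is a contradiction.

\smallskip
\noindent{\it Step 2.} Fix a large $n$; constants in this step may depend on it. We claim that
$$L:\cX\oplus\operatorname{span}(\chi_+g_+,\chi_+k)\to\cY$$
is Fredholm of index zero. Let $\kappa\geq0$ be a compactly supported invariant function equal to $1$ on $\{r\leq4\}$. The end is flat, so $L$ is a compact perturbation of $\nabla^*\nabla+\kappa$. We show that the latter operator is invertible.

For large $C$, the function $C-\chi_+\tilde r^{-1}$ is bounded and positive, and its image under $-\Delta+\kappa$ is at least $cw\rho^{-2}$. By exhaustion and Kato's inequality, for each $f\in\cY$ the equation $(\nabla^*\nabla+\kappa)h=f$ has a bounded solution. The supersolution $C+\chi_+\log\tilde r$ shows that it is unique.

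On the end, the average of $h$ over the tori $\{r=\mathrm{const}\}$ solves the ordinary differential equation of Lemma \ref{kasner} with source $O(r^{-3})$. Being bounded, it is an element of $\operatorname{span}(g_+,k)$ plus $O(r^{-1})$. Let $m(r_1)$ be the supremum over $\{r\geq r_1\}$ of the norm of $h$ minus its average. The tori have diameter $O(r/n)$, uniformly in $n$. The interior gradient estimate therefore gives $m(r)\leq\frac14m(r/2)+Cr^{-1}$ for large $r$. Hence $m(r)=O(r^{-1})$, and the claim follows from the Schauder estimates.

The map in the proposition is obtained from $\frac12L$ by adding the six variables $a_1,a_2,a_5,a_6,b,\mu$ and imposing six conditions. Its index is thus nonnegative. It is injective by Step 1, so it is an isomorphism.
\end{proof}

\section{The nonlinear equation}

\begin{proposition}\label{nonlinear}
For large $n$, there exist $\nu\in[\frac12,\frac56]$, a smooth metric $g=\bar g+h$, a smooth one-form $\xi$ and $\mu\in\R$ such that
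\begin{equation}\label{soliton}
\ric(g)+D_g\xi+\mu\Upsilon=0,\qquad\|h\|_{\widehat\cX}+\|\xi\|_\cZ+|\mu|\leq C\delta^{9/10}.
\end{equation}
\end{proposition}

\begin{proof}
For small $P=(h,\xi)\in\widehat\cX\times\cZ$, define $Q(P)$ by
$$\ric(\bar g+h)+D_{\bar g+h}\xi=\ric(\bar g)+\cT P+Q(P).$$
Then
\begin{equation}\label{quad}
\|Q(P)-Q(P')\|_\cY\leq C(\|P\|+\|P'\|)\|P-P'\| .
\end{equation}
On $\{r\leq3\}$ this follows from $w\leq C$. On $\{r\geq3\}$ we also use that $g_++u$ is flat for every small $u\in\E$. Thus $Q$ vanishes there when $\xi$ and the decaying part of $h$ vanish, and this supplies the required factor $r^{-1}$.

Given $f\in\cY$, let $(h_0,a,b,\mu)$ be its preimage in Proposition \ref{linear}, and put $P(f)=(h_0,Bh_0)+\sum a_iP_i$. By \eqref{basic} and \eqref{loss},
$$\cT P(f)+b\,\Xi+\mu\Upsilon=f,\qquad\|P(f)\|\leq C\delta^{-1/5}\|f\|,\qquad|b|+|\mu|\leq C\|f\| .$$
By Lemma \ref{error} and \eqref{quad}, the map $f\mapsto-E-Q(P(f))$ preserves a ball of radius $C\delta^{11/10}$ in $\cY$. Its Lipschitz constant there is $O(\delta^{7/10})$. Let $f$ be its fixed point, and write $P(f)=(h,\xi)$ and $g=\bar g+h$. Then
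$$\ric(g)+D_g\xi+\mu\Upsilon=\big((\nu-\tfrac23)\delta^{1/10}-b\big)\Xi,\qquad|b|\leq C\delta^{11/10}.$$

For fixed $n$, identify the manifolds for different $\nu$ by a smooth family of equivariant diffeomorphisms which preserve $r$, $x/\delta$ and $t/\ve$ on the end. All the data then depend continuously on $\nu$ in the spaces above, and so does $b$. The coefficient of $\Xi$ is negative at $\nu=\frac12$ and positive at $\nu=\frac56$. It therefore vanishes for some $\nu=\frac23+O(\delta)$.

Finally, $\xi-Bh_0$ and $h-h_0$ are smooth. So \eqref{soliton} is a quasilinear elliptic system for $h_0$ with smooth coefficients, and $h_0$ is smooth.
\end{proof}

\section{Vanishing of the obstruction}

The number $\mu$ measures the radial force on the Taub-NUT spaces, and no parameter is left to adjust it. Instead we use the Bianchi identity. The point is that $\xi=O(r^{-2})$ decays faster than any nonzero radial solution of its equation on the flat end.

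\begin{proposition}\label{vanish}
For large $n$, the solution in Proposition \ref{nonlinear} has $\xi=0$ and $\mu=0$.
\end{proposition}

\begin{proof}
All operators now refer to $g$. Applying $B$ to \eqref{soliton} gives
\begin{equation}\label{bianchi}
\nabla^*\nabla\xi-\ric(\xi)=-2\mu B\Upsilon .
\end{equation}
On the slab we use the measure $dm=(2n\delta)^{-2}(4\pi\ve)^{-1}d\mathrm{vol}_g$. For fixed $K$, the set $\{d\leq K\ve\}$ has $4n^2$ isometric components, and its total measure is comparable to $\ve^2$. Since $\gamma>\frac12$, direct integration gives
\begin{equation}\label{norms}
\|w/\rho\|_{L^2(dm)}+\|\Upsilon\|_{L^1(dm)}+\ve\|\Upsilon\|_{L^2(dm)}\leq C .
\end{equation}
After rescaling, each component converges to a domain in the Taub-NUT space, where $\nabla^2z$ is trace-free and nonzero. Hence, for large $n$,
\begin{equation}\label{pairing}
\ve\int\langle B\Upsilon,dz\rangle\,dm=\ve\int\big\langle\Upsilon-\tfrac12(\tr\Upsilon)g,\nabla^2z\big\rangle\,dm\geq c>0 .
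\end{equation}
In particular $\xi=0$ implies $\mu=0$.

Suppose that $\Lambda=\sup|\xi|>0$ along a sequence $n\to\infty$. Put $\omega=\xi/\Lambda$ and $\hat\mu=\mu/(\ve\Lambda)$. Outside the support of $\Upsilon$, equations \eqref{soliton} and \eqref{bianchi} give
\begin{equation}\label{maxp}
\Delta|\xi|^2-\langle\xi,\nabla|\xi|^2\rangle=2|\nabla\xi|^2 .
\end{equation}
So $|\omega|$ attains its maximum $1$ on that support. Test \eqref{bianchi} against $(1-\chi(d/2\ve))\,dz$, and move both derivatives onto the test form. By \eqref{pairing}, this shows $|\hat\mu|\leq C$.

Along a subsequence, $\hat\mu\to\hat\mu_\infty$, and $\omega$ converges at scale $\ve$ to a one-form $\omega_\infty$ on the Taub-NUT space. It satisfies
\begin{equation}\label{limit}
\nabla^*\nabla\omega_\infty=-2\hat\mu_\infty B\Upsilon_\infty,\qquad\max|\omega_\infty|=1 .
\end{equation}
We will show that $\omega_\infty$ tends to zero at infinity and that $\hat\mu_\infty=0$. This contradicts the maximum principle.

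\smallskip
\noindent{\it Step 1.} We show that $\omega\to0$ locally uniformly on $\{r>1\}$. The number $H=\sup_{r\geq3}r^2|\omega|$ is finite because $\xi\in\cZ$. On $\{r\geq2\}$, the metric $g$ is $o(1)$-close to $g_+$ in scale invariant $C^2$. Interior estimates for \eqref{bianchi} give $r^j|\nabla^j\omega|\leq C(H+1)r^{-2}$ for $j\leq2$ and $r\geq3$.

By invariance, the average of $\omega$ over the tori is $u(r)\,dr$. It satisfies
$$u''+\tilde r^{-1}u'-\tilde r^{-2}u=o(1)(H+1)r^{-4}.$$
The homogeneous solutions are $\tilde r$ and $\tilde r^{-1}$, while $u=O(r^{-2})$. Integration from infinity therefore gives $|u|\leq o(1)(H+1)r^{-2}$. The same bound holds for $\omega-u\,dr$, because the tori have diameter $o(1)r$. Thus $H\leq o(1)(H+1)$, and $H\to0$. Any limit of $\omega$ on $\{r>1\}$ solves the homogeneous ordinary differential equation and vanishes for $r\geq3$. So it is zero.

\smallskip
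\noindent{\it Step 2.} We show that
\begin{equation}\label{energy}
\int_{|z|\leq1/8}|\nabla\omega|^2\,dm\leq C .
\end{equation}
Since $\omega$ is a constant multiple of $\xi$, equation \eqref{soliton} gives
\begin{equation}\label{ricterm}
|\ric(\omega)|\leq|\xi|\,|\nabla\omega|+|\mu|\,|\Upsilon| .
\end{equation}
By \eqref{soliton} and \eqref{norms}, both $\|\xi\|_{L^2(dm)}$ and $\|\mu\Upsilon\|_{L^1(dm)}$ tend to zero. Divide \eqref{bianchi} by $\Lambda$ and test it against $\sigma^2\omega$, where $\sigma=1-\chi(8|z|)$. After integration by parts, the right side is bounded by $C|\hat\mu|\,\ve\|\Upsilon\|_{L^2}\|\sigma\nabla\omega\|_{L^2}$. We obtain
$$\|\sigma\nabla\omega\|_{L^2}^2\leq C+C\|\sigma\nabla\omega\|_{L^2},$$
which proves \eqref{energy}.

\smallskip
\noindent{\it Step 3.} We compare mean values of $|\omega|$, using \eqref{energy}. The means over $\{z=z_1\}$ and $\{z=z_2\}$ differ by at most $C|z_1-z_2|^{1/2}$. The means over $\{z=\delta\}$ and $\{d=\delta/4\}$ differ by at most $C\delta^{1/2}$, by the trace and Poincar\'e inequalities on a cell. By radial integration, the means over $\{d=\delta/4\}$ and $\{d=K\ve\}$ differ by at most
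$$C\Big(\delta^2\int_{K\ve}^\infty\varrho^{-2}d\varrho\Big)^{1/2}\leq CK^{-1/2}.$$
Combined with Step 1, these bounds have two consequences.

First, the mean of $|\omega_\infty|$ over $\{|y|=K\}$ is at most $CK^{-1/2}$. Since $|\nabla\omega_\infty|\leq C|y|^{-1}$, it follows that $\omega_\infty$ tends to zero at infinity.

Second, for fixed small $z_1>0$, the upper limit of the mean of $|\omega|$ over $\{z=-z_1\}$ is at most $Cz_1^{1/2}$. The same holds for the supremum, since this torus has diameter tending to zero. By \eqref{maxp}, the bound extends to the whole region enclosed by the torus. Letting $z_1\to0$, we see that $\omega\to0$ in $C^1$ on $\{z_1\leq|z|\leq\frac18\}$ for every $z_1>0$.

\smallskip
\noindent{\it Step 4.} Test \eqref{bianchi} against $\omega_0=(1-\chi(16|z|))\,dz$. By \eqref{pairing}, \eqref{energy} and \eqref{ricterm},
$$c|\hat\mu|\leq\Big|\int\langle\nabla\omega,\nabla\omega_0\rangle\,dm\Big|+o(1).$$
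We split the integral into three parts. The part over $\{|z|\geq z_1\}$ tends to zero by Step 3.

By \eqref{gbar} and \eqref{soliton},
$$|\nabla\omega_0|\leq C\big(1+\ve\rho^{-2}+\delta^{9/10}w/\rho\big).$$
So by \eqref{norms} and \eqref{energy}, the part over $\{|z|\leq z_1,\ d\geq K\ve\}$ is at most $C(z_1+K^{-1})^{1/2}+o(1)$.

The part over $\{d\leq K\ve\}$ converges to a fixed multiple of $\int_{|y|\leq K}\langle\nabla\omega_\infty,\nabla dz\rangle$. On the Taub-NUT space, $\nabla^*\nabla dz=0$ and $\nabla dz=O(|y|^{-2})$. This integral is thus a boundary term, bounded by $C\sup_{|y|=K}|\omega_\infty|$.

Let $n\to\infty$, and then let $z_1\to0$ and $K\to\infty$. We get $\hat\mu_\infty=0$, which gives the contradiction with \eqref{limit}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{nonlinear} and \ref{vanish}, $g_n=\bar g+h$ is Ricci-flat. It is complete because it is uniformly equivalent to $\bar g$.

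On $\{r\geq3\}$ we have $g_n=g_++u+O(r^{-1})$, where $u\in\E$ is constant and $|u|\leq C\delta^{9/10}$. Interior estimates on local covers for the elliptic system \eqref{soliton} give the corresponding decay of all derivatives. The metric $g_\infty=g_++u$ is the product of a flat torus and a flat cone of angle
$$\alpha_n=4\pi\ve\lambda\Big(\frac{1+u_3}{1+u_0}\Big)^{1/2}.$$
By \eqref{scales}, this proves (2) and (3).

Cut $M_n$ along the torus $\{r=\frac12\}$. The fundamental group $\Z^3$ of this torus surjects onto that of each piece. The two $x$-circles are contractible in the inner piece. The $t$-circle is contractible in the outer piece, because the circle action there has fixed points. By van Kampen's theorem, $M_n$ is simply connected. Counting fixed points in the two pieces gives the Euler number $2+4n^2$.

The holonomy group of a simply connected Ricci-flat four-manifold is trivial, $SU(2)$ or $SO(4)$. In the first two cases, one of $W^\pm$ vanishes identically. The isometry $\tau_2$ reverses the orientation, so both would vanish. Then $M_n$ would be flat $\R^4$, which has Euler number $1$. Hence the holonomy group is $SO(4)$.
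\end{proof}

Corollary \ref{cor} follows at once. The Euler numbers of the $M_n$ are distinct, and the tangent cone at infinity of $(M_n,g_n)$ is the flat cone of angle $\alpha_n$, with $\alpha_n\to0$.

\noindent{\footnotesize The authors of \cite{BK} are S. Brendle and N. Kapouleas.}

\end{document}
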